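# The character of the γ-element for discrete subgroups of $SL_3(\mathbb R)$

Claude

*Autonomous unpublished manuscript*

Let $\Gamma$ be a torsion free discrete subgroup of a connected semisimple Lie group $G$ with finite center, and let $X=G/K$, with base point $o$. By deforming the de Rham operator of $X$ with the function $d(o,\cdot)^2$, Connes obtained a $\theta$-summable Fredholm module $\mathcal E_\Gamma$ over a dense subalgebra of $C^*_r(\Gamma)$. It represents Kasparov's $\gamma$-element. Connes asked whether its entire cyclic character [Co1] is cohomologous to the canonical trace $\tau$ [Co2, pp. 407–414]. A positive answer makes $\tau$ integral on $K$-theory, and so implies the Kadison–Kaplansky conjecture for $\Gamma$.

Puschnigg [P1] proved the equality in local cyclic cohomology for cocompact lattices in real rank one, using the rapid decay property. Integrality of the trace is known for a-T-menable groups [HK], for hyperbolic groups [MY], [P4], and for cocompact lattices with rapid decay, such as those of $SL_3(\mathbb R)$ [La1], [La2]. These results miss the subgroups of finite index of $SL_3(\mathbb Z)$, which have property (T) and lack rapid decay. Surjectivity of the assembly map is still open for $SL_3(\mathbb Z)$ [Va]. For general torsion free groups, a counterexample to the Kadison–Kaplansky conjecture has recently been announced [O].

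We solve Connes' problem, in entire cyclic cohomology, for all torsion free discrete subgroups of $SL_3(\mathbb R)$. A *gauge* is a concave increasing function $\varphi$ on $[0,\infty)$ with $\log(1+R)\le\varphi(R)=o(R)$. Let $\mathbb C\Gamma_R$ consist of the elements supported in $\{h:d(o,ho)\le R\}$. Let $\mathcal A_\varphi$ be the completion of $\mathbb C\Gamma$ in the norm
$$\|a\|_\varphi=\inf\Big\{\sum_j e^{\varphi(j)}\|a_j\|_{C^*_r}\ :\ a=\sum_j a_j,\ a_j\in\mathbb C\Gamma_j\Big\}.$$
It is a dense, holomorphically closed Banach subalgebra of $C^*_r(\Gamma)$ on which $\mathcal E_\Gamma$ is defined.

**Theorem 0.1.** *There is a gauge $\varphi_0$ such that, for every torsion free discrete subgroup $\Gamma$ of $SL_3(\mathbb R)$ and every gauge $\varphi\ge\varphi_0$,*
$$[Ch_\epsilon(\mathcal E_\Gamma)]=[\tau]\in HC^0_\epsilon(\mathcal A_\varphi).\tag{0.1}$$

**Corollary 0.2.** *For such $\Gamma$ one has $\tau(K_0(C_r^*\Gamma))=\mathbb Z$, and $C^*_r(\Gamma)$ has no idempotents other than $0$ and $1$. This applies to the principal congruence subgroups of $SL_3(\mathbb Z)$ of level at least $3$.*

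The passage from the local to the entire theory also applies to the groups considered in [P1].

**Theorem 0.3.** *Let $\Gamma\subset G$ be torsion free and discrete. If $\Gamma$ is cocompact and $G$ has real rank one, or if $\Gamma$ is a-T-menable, then (0.1) holds for every gauge $\varphi\ge2\log(1+R)$.*

The proof of Theorem 0.1 has two ingredients. The first is a Hilbert–Schmidt estimate for products of convolution operators and smooth functions on the Satake compactification of $X$. It replaces rapid decay. The second is a finitely summable extension of $\mathcal A_\varphi$ whose character is a nonzero multiple of $\tau$. We work with an extension because higher rank lattices have no nontrivial finitely summable Fredholm modules [P5].

The estimate is a fourth-moment bound. It was suggested by the treatment of flat triangles in [RRS] and [La1], and is proved by induction on scales. The exponent four is also critical for Schur multipliers on $SL_3$ [LS], [LL], although those results are not used. The plan of extending geometric cocycles to holomorphically closed algebras comes from [CM].

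The general problem remains open. We do not treat other higher rank groups in general, nor non-cocompact lattices in $Sp(n,1)$ and $F_{4(-20)}$. We do not prove the Baum–Connes conjecture for $SL_3(\mathbb Z)$. Note also that $\mathcal A_\varphi$ may be smaller than the graph-norm algebra of [P1].

## 1. Local and entire cyclic cohomology

**The algebras $\mathcal A_\varphi$**

A multilinear map on $\mathbb C\Gamma$ is *subexponential* if, for every $\lambda>0$, it is bounded on $\mathbb C\Gamma_R$ by $C_\lambda e^{\lambda R}\prod\|a_i\|$. It is then bounded by $Ce^{\varphi(R)}\prod\|a_i\|$ for some gauge $\varphi$, and extends continuously to $\mathcal A_\varphi$.

**Lemma 1.1.** *$\mathcal A_\varphi$ is a holomorphically closed subalgebra of $C^*_r(\Gamma)$, the inclusion $\mathcal A_{2\varphi}\to\mathcal A_\varphi$ is compact, and Connes' operator $\mathcal D$ satisfies $\|[\mathcal D,a]\|\le C\|a\|_\varphi$.*

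**Proof:** The norm is submultiplicative because $\varphi$ is subadditive. Suppose that a series $\sum a_j$ with $\sum e^{\varphi(j)}\|a_j\|<\infty$ has sum zero in $C^*_r(\Gamma)$. Its $n$-th partial sum lies in $\mathbb C\Gamma_n$ and has operator norm $o(e^{-\varphi(n)})$. Hence $\mathcal A_\varphi$ injects into $C^*_r(\Gamma)$.

If $a=a'+a''$ with $a'\in\mathbb C\Gamma_R$ and $\|a''\|_\varphi<\varepsilon$, expansion gives $\|a^n\|_\varphi\le e^{\varphi(nR)}(\|a'\|+\varepsilon)^n$. So the two spectral radii agree, and density gives holomorphic closure. Compactness holds because balls in $\Gamma$ are finite.

Decompose $L^2(X,\Lambda^*)$ over a fundamental domain. Then $[\mathcal D,a]$ is built from commutators of $a$ with the components $F$ of $h\mapsto\exp_x^{-1}(ho)$. These are $1$-Lipschitz, by nonpositive curvature. For $a\in\mathbb C\Gamma_R$, Bernstein's inequality applied to $t\mapsto e^{itF}ae^{-itF}$ gives $\|[F,a]\|\le R\|a\|$. □

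**Local cyclic cohomology**

We use the following facts from [P1], [P2], [P3] and [Me].

- **(L1)** On Banach algebras there are natural maps $HP^*\to HC^*_\epsilon\to HC^*_{loc}$. The local theory satisfies excision for extensions with a bounded linear section.
- **(L2)** There is a multiplicative character $ch_{biv}:KK\to HC^{loc}$. On a separable type I $C^*$-algebra, a local cyclic class is determined by its pairing with $K$-theory.
- **(L3)** Let $\mathcal J$ be a dense Banach subalgebra of a nuclear $C^*$-algebra, with $\|bb'\|_{\mathcal J}\le\|b\|_{\mathcal J}\|b'\|+\|b\|\|b'\|_{\mathcal J}$. Then the inclusion is an $HC_{loc}$-equivalence.
- **(L4)** The image of $[Ch_\epsilon(\mathcal E)]$ in $HC^0_{loc}$ is the restriction of $ch_{biv}[\mathcal E]$ [P1, Theorem 4.1].
- **(L5)** Connes' growth condition on a bounded set $S\subset B$ defines a Banach complex of cyclic chains $C(B,S)$. Entire cochains are the functionals bounded on every $C(B,S)$. The group $HC^*_{loc}(B)$ consists of the morphisms to $\mathbb C$ from the ind-complex $(C(B,S))_{S\text{ precompact}}$, in the homotopy category of ind-complexes modulo locally contractible ones. An ind-complex is locally contractible if every chain map into it from a Banach complex is null-homotopic.

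**Lemma 1.2.** *Let $f:A\to B$ be a compact homomorphism of Banach algebras. If an entire cocycle $\psi$ on $B$ vanishes in $HC^*_{loc}(B)$, then $f^*\psi$ vanishes in $HC^*_\epsilon(A)$.*

**Proof:** Let $U$ be the unit ball of $A$ and put $C_j=C(A,jU)$. By compactness, $f$ maps the sequence $(C_j)$, and hence its mapping telescope, to the ind-complex of $B$. The telescope is the cone of an endomorphism of $\bigoplus C_j$. So it has no nonzero morphisms to locally contractible complexes, and the pullback of $\psi$ to it is null-homotopic.

This gives $\psi_j,\chi_j\in C_j'$ with $\partial\psi_j=f^*\psi$ and $\psi_{j+1}-\psi_j=\partial\chi_j$ on $C_j$. The truncations of $\chi_j$ to finitely many degrees are entire, and they converge to $\chi_j$ in $C_{j-1}'$. Choose one, $\chi_j^0$, within $2^{-j}$ of $\chi_j$. Then $\psi_j-\partial\sum_{i<j}\chi_i^0$ converges in every $C_m'$ to an entire primitive of $f^*\psi$. □

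**A criterion**

Put $M=\Gamma\backslash X$ and let $j_r$ denote reduced descent. Call a class in $HC^0_{loc}(C^*_r\Gamma)$ *$\gamma$-invariant* if it is fixed by $ch_{biv}(j_r\gamma)$.

**Proposition 1.3.** *If a $\gamma$-invariant class $\eta$ restricts to $[\tau]$ on $\mathcal A_\varphi$, then (0.1) holds on $\mathcal A_{2\varphi}$.*

**Proof:** By [Ka], $\gamma=\beta\otimes\alpha$ with $\beta\in KK^\Gamma(\mathbb C,P)$, $\alpha\in KK^\Gamma(P,\mathbb C)$, $P=C_0(T^*X)$ and $\alpha\otimes\beta=1$. Moreover $[\mathcal E_\Gamma]=j_r(\beta)\otimes\alpha'$, where $\alpha'$ is the Dirac class of $T^*M$ (see the proof of [P1, Theorem 5.5]). Hence $ch_{biv}[\mathcal E_\Gamma]$ is $\gamma$-invariant.

A $\gamma$-invariant class is determined by its pullback along $j_r(\alpha)$. By (L2) it is therefore determined by its pairing with the image of $j_r(\alpha)$ in $K_0(C^*_r\Gamma)$. On this image $\eta$ agrees with $\tau$ by Lemma 1.1. So does $ch_{biv}[\mathcal E_\Gamma]$, by Atiyah's $L^2$-index theorem [At]. Thus $\eta=ch_{biv}[\mathcal E_\Gamma]$. Now apply (L4) and Lemma 1.2. □

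## 2. Hilbert–Schmidt estimates

In Sections 2–4, $G=SL_3(\mathbb R)$ and $K=SO(3)$. No constant depends on $\Gamma$.

**Notation**

Let $\overline X$ be the set of positive semidefinite real $3\times3$ matrices of trace one, with the action $g\cdot y=gyg^T/\operatorname{tr}(gyg^T)$. Its interior is $X$, and $o=\frac13\mathrm{Id}$. Smooth functions on powers of $\overline X$ are restrictions of smooth functions on the affine hull. A tuple $(y_0,\dots,y_l)$ *spans* if $\sum y_i$ is invertible. Let $\mathcal N^l$ be the set of tuples that do not span.

For $y,y'\in X$ put $\check y=y^{-1}/\operatorname{tr}y^{-1}$ and $p(y,y')=\operatorname{tr}(y\check y')$. Then $y\check y$ is a scalar $\mu$, and $\check y\ge\mu$. Thus $p(y,y)\le3p(y',y)$, and consequently
$$\begin{aligned}y+y'\ge c&\ \Rightarrow\ p(y,y'),\,p(y',y)\ge c/4,\\ y_0+y_1+y_2\ge c&\ \Rightarrow\ \max_{i=0,2}p(y_i,y_1)\ge c/5.\end{aligned}\tag{2.1}$$
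Since $d(y,y')\le R$ implies $y'\le e^{CR}y$, we have
$$\textstyle\sum y_i\ge c,\quad d(y_{i-1},y_i)\le R\quad\Rightarrow\quad d(o,y_i)\le C(R+|\log c|+1).\tag{2.2}$$
Finally, for matrices $0\le A,B\le2$ and a unit vector $\nu$,
$$A\ge\alpha(1-\nu\nu^T),\quad\langle B\nu,\nu\rangle\ge\beta\quad\Rightarrow\quad A+B\ge\alpha\beta/C.\tag{2.3}$$

Let $R\ge1$ and let $a_1,\dots,a_l\in\mathbb C\Gamma_R$ have operator norm at most one. For a function $\kappa$ on $X^{l+1}$ and $g\in G$, define a matrix on $\Gamma$ by
$$T_g(\kappa)(h_0,h_l)=\sum_{h_1,\dots,h_{l-1}}\kappa(g^{-1}h_0o,\dots,g^{-1}h_lo)\prod_ia_i(h_{i-1}^{-1}h_i),$$
and put
$$\|\kappa\|_2^2=\int_{\Gamma\backslash G}\|T_g(\kappa)\|_{HS}^2\,dg=\int_G\sum_h|T_g(\kappa)(1,h)|^2\,dg.$$
All estimates are uniform in the $a_i$. Three rules follow from the definition.

- **(N1)** $\|\cdot\|_2$ is invariant under the diagonal action of $G$.
- **(N2)** Multiplication by a function of $(y_0,y_l)$ bounded by one does not increase $\|\cdot\|_2$. Functions with disjoint supports in $(y_0,y_l)$ are orthogonal.
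- **(N3)** $T_g(f_0\otimes\dots\otimes f_l)=f_0a_1f_1\cdots a_lf_l$, with the $f_i$ acting diagonally. Its norm is at most that of any consecutive subproduct, times the sup norms of the remaining $f_i$.

By Fourier expansion, a smooth function supported in a small product neighborhood is a rapidly convergent sum of products supported in a slightly larger one. We use this whenever (N3) is applied.

**Lemma 2.1.** *Let $l=1$ and $|\kappa|\le1$. If $p(y,y')\ge c$, $p(y',y)\ge c$ and $d(o,y)\le R'$ on the support of $\kappa$, then $\|\kappa\|_2\le Cc^{-1}(1+R')$.*

**Proof:** Since $\sum|a_1(h)|^2\le1$, it suffices to bound the measure of the set of $g$ with $(g^{-1}y,g^{-1}y')\in\operatorname{supp}\kappa$, for fixed $y,y'$. We may take $y=o$ and $y'$ diagonal with decreasing entries. With $x=gg^T$, the conditions on $p$ give
$$\|x^{-1}\|\,x_{33}\le3/c,\qquad\|x\|\,(x^{-1})_{11}\le3/c.$$
Write $g=bnk$ in Iwasawa coordinates, with $b$ diagonal and $n$ upper unipotent. Then $x_{33}=b_3^2$ and $(x^{-1})_{11}=b_1^{-2}$. Comparison with $x_{11}$ and $(x^{-1})_{33}$ bounds the entries of $n$ by $(3/c)^{1/2}$. Also $|\log b|\le CR'$. So the measure is at most $Cc^{-3/2}(1+R')^2$. □

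**The basic estimate**

If $f(y)=F(y,\check y,\log\det y)$, let $\|f\|_r$ be the infimum of the $C^r$-norms of such $F$.

**Definition 2.2.** A *turn* of size $t\ge2$ and order $r$ is a function $\kappa=1_{U_0}\otimes f\otimes1_{U_2}$ with $\|f\|_r\le t$, such that $y_0+y_1+y_2\ge1/t$ wherever $\kappa\ne0$. It is *special* if also $p(y_0,y_1)\ge1/t$ and $p(y_2,y_1)\ge1/t$ there. A number $\lambda>0$ is *admissible* if there are $r,C$ such that $\|\kappa\|_2\le t^Ce^{\lambda R}$ for all turns of order $r$ and all $R,t$. Admissibility for special turns is defined in the same way.

**Proposition 2.3.** *Every $\lambda>0$ is admissible.*

**Proof:** Some $\lambda$ is admissible, by (2.2) and the exponential volume growth of $X$. Suppose that $\lambda$ is admissible, and that $\lambda'$ is admissible for special turns. Fix $0<\varepsilon<1$ and put $\delta=e^{-\varepsilon R}$. Write $A\lesssim B$ for $A\le t^{C(\varepsilon)}B$. For turns of sufficiently high order we shall prove
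$$\|\kappa\|_2^2\lesssim\delta^{-C}e^{(\lambda+\lambda')R},\tag{2.4}$$
where $C$ is independent of $\varepsilon$, and where $\lambda'$ is omitted if $\kappa$ is special. It follows that every number above $\lambda/2$ is admissible for special turns, and then that every number above $3\lambda/4$ is admissible. Iteration proves the proposition.

We may assume that $\delta^{-1/100}$ exceeds the finitely many powers of $t$ occurring below. Otherwise $e^R\lesssim1$ and (2.4) is trivial. By (2.2) we may multiply $f$ by a cutoff in $\log\det y_1$, without changing $T_g(\kappa)$, so that $\det y_1\ge e^{-CR}$ on its support. We show that
$$\|\kappa\|_2^2\lesssim\delta^{-C}e^{(\lambda+\lambda')R}+\sup_{\kappa'}\|\kappa'\|_2^2.\tag{2.5}$$
Here $\kappa'$ ranges over turns of size $\lesssim1$ and order $r-2$, special if $\kappa$ is, for which the lower bound on $\det y_1$ has increased by a factor $\delta^{-3}$. Since $\det y_1\le1$, the recursion stops after $O(1/\varepsilon)$ steps and gives (2.4).

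*1) Decomposition.* By a partition of unity we may assume that all $y_i,\check y_i$ vary on the support by less than a suitable negative power of $t$. By (N2) we may replace $1_{U_i}$ by slightly larger smooth functions $f_i$ of $(y_i,\check y_i)$. By (2.1), after passing to adjoints if necessary,
$$p(y_0,y_1)\gtrsim1.\tag{2.6}$$

Split $f$ by a smooth function of $(1-\operatorname{tr}y_1^2)/\delta^2$. On one part the second eigenvalue of $y_1$ is at least $\delta^2$, and on the other it is $O(\delta^2)$. On the first part, (2.3) gives $y_0+y_1\ge\delta^3$ or $y_1+y_2\ge\delta^3$. Cut this part into $\delta^{-C}$ product pieces, on each of which one of these inequalities holds up to a factor two. By (2.1), (2.2), Lemma 2.1 and (N3), its norm is $\lesssim\delta^{-C}$.

Cut the second part into $O(\delta^{-2})$ pieces $\kappa_j=f_0\otimes f_{1j}\otimes f_2$, by a partition of unity of mesh $\delta$ in the top eigenvector $v(y_1)\in\mathbb{RP}^2$. Then
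$$\Big\|\sum\kappa_j\Big\|_2^2\le C\sum_j\|\kappa_j\|_2^2+{\sum_{j,j'}}'\,|\langle\kappa_j,\kappa_{j'}\rangle|,\tag{2.7}$$
where the last sum is over pairs of cells at distance at least $\delta$.

*2) Diagonal terms.* Rotate the $j$-th cell to $e_1$, and let a bar denote compression to $e_1^\perp$. On the support of $\kappa_j$,
$$\operatorname{tr}\bar y_1\le C\delta^2,\qquad(\check y_1)_{11}\le C\delta^2,\qquad\bar y_0+\bar y_2\ge1/3t.$$
If $\operatorname{tr}\bar y_2\le1/10t$ somewhere, then $y_0+y_1\gtrsim1$ everywhere, and Lemma 2.1 bounds $\|\kappa_j\|_2$ by $\delta^{-C}$. The same holds with $0$ and $2$ exchanged. So assume $\operatorname{tr}\bar y_0,\operatorname{tr}\bar y_2\gtrsim1$.

Put $s=\operatorname{diag}(\delta,1,1)$, $m=\operatorname{diag}(1,\delta,\delta)$ and $z_i=s\cdot y_i$. Then
$$y_1=\frac{mz_1m}{\operatorname{tr}(mz_1m)},\qquad\check y_1=\frac{s\check z_1s}{\operatorname{tr}(s\check z_1s)},$$
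and both denominators are bounded below by an absolute constant. The arguments $(1-\operatorname{tr}y_1^2)/\delta^2$ and $(v(y_1)-e_1)/\delta$ of the cutoffs are smooth in $(\delta,z_1)$. Hence $f'(z_1)=f_{1j}(y_1)$ satisfies $\|f'\|_r\lesssim1$. The same formulas give
$$\det z_1\ge c\,\delta^{-4}\det y_1,\qquad p(z_i,z_1)\ge c\,p(y_i,y_1)\quad(i=0,2).$$
Moreover
$$(z_0+z_2)_{11}\lesssim\delta^2,\qquad\bar z_0+\bar z_2\gtrsim1.\tag{2.8}$$
As $z_1\ge c\,vv^T$ for a unit vector $v$ with first coordinate at least $c$, it follows that $z_0+z_1+z_2\gtrsim1$. Thus $\|\kappa_j\|_2$ is at most the norm of a turn $1_{U_0'}\otimes f'\otimes1_{U_2'}$ of size $\lesssim1$ satisfying (2.8).

We gain a factor $\delta^2$ by averaging this turn, using (N1), over the matrices
$$n_w=\begin{pmatrix}1&w^T\\0&1\end{pmatrix},\qquad w\in\mathbb R^2,\ |w|\le\eta,$$
where $\eta$ is a small negative power of $t$. Fix $z_0,z_2$. If $n_wz_i\in U_i'$ for $i=0,2$, then (2.8) gives
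$$\big\langle(z_0+z_2)(1,w),(1,w)\big\rangle\lesssim\delta^2.$$
The left side is a nonnegative quadratic polynomial in $w$ with Hessian $\gtrsim1$. So these $w$ form a set of measure $\lesssim\delta^2$. Bound each entry of the matrix $a_1f'(n_w\,\cdot)a_2$ by its supremum over $w$, and apply the Sobolev inequality in $w$. With $V_i=\bigcup_wn_w^{-1}U_i'$ we get
$$\|\kappa_j\|_2^2\lesssim\delta^2\sup_{w,\ |\alpha|\le2}\big\|1_{V_0}\otimes\partial_w^\alpha f'(n_w\,\cdot)\otimes1_{V_2}\big\|_2^2.$$
For small $\eta$ the functions on the right are turns $\kappa'$ as in (2.5). The factor $\delta^2$ cancels the number of cells.

*3) Off-diagonal terms.* The inner product in (2.7) is
$$\int_{\Gamma\backslash G}\operatorname{Tr}\big(f_0^2\,a_1\,f_{1j}\,a_2\,f_2^2\,a_2^*\,\overline{f_{1j'}}\,a_1^*\big)\,dg.$$
It involves a cycle of four points $y_0,y_1,y_2,y_1'$. Subdivide all four variables smoothly at scale $\delta^{11}$. This gives $\delta^{-C}$ product pieces, which we estimate separately by the Cauchy–Schwarz inequality.

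Suppose first that $p(y_1,y_0)\ge\delta^{10}$ on the piece. By (2.6), Lemma 2.1 applies to the edge $y_0y_1$. The remaining edges contain the turn $(y_2,y_1',y_0)$, of size $\delta^{-C}$. So the piece contributes $\lesssim\delta^{-C}e^{\lambda R}$. The same argument applies to $y_1'$ and, if $\kappa$ is special, with $y_2$ in place of $y_0$.

We are left with pieces on which $p(y_1,y_0)$ and $p(y_1',y_0)$ are at most $2\delta^{10}$. Put $v=v(y_1)$ and $v'=v(y_1')$, and let $\nu$ be their common unit normal. Since $y_1\ge vv^T/3$, $y_1'\ge v'v'^T/3$ and $|v\times v'|\ge c\delta$, we obtain
$$\check y_0=\nu\nu^T+O(\delta^4),\qquad y_0\nu=O(\delta^4).\tag{2.9}$$
The second estimate follows from the first, because the scalar $y_0\check y_0$ is at most the least eigenvalue of $\check y_0$. As $\langle y_1\nu,\nu\rangle=O(\delta^2)$, the spanning condition forces
$$\langle y_2\nu,\nu\rangle\gtrsim1.\tag{2.10}$$
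If $\kappa$ is special, then (2.9) holds for $y_2$ as well, which contradicts (2.10). So no such pieces occur for special turns.

In general, (2.10) and (2.3) show that $(y_1,y_2,y_1')$ is a turn of size $\delta^{-C}$. For the other half of the cycle, (2.6) and (2.9) show that the compression of $\check y_1$ to $\nu^\perp$ has trace $\gtrsim1$. The vector $v$ is an eigenvector of $\check y_1$ with eigenvalue $O(\delta^2)$. Hence
$$\langle\check y_1u,u\rangle\gtrsim|u\times v|^2\qquad(u\in\nu^\perp),$$
and likewise for $y_1'$. So the form $\check y_1+\check y_1'$ is $\gtrsim\delta^2$ on $\nu^\perp$, and (2.9) gives $\check y_1'+\check y_0+\check y_1\ge\delta^4$.

The automorphism $g\mapsto(g^T)^{-1}$ interchanges $y$ and $\check y$. By the last inequality and (2.6), it transforms $(y_1',y_0,y_1)$ into a special turn of size $\delta^{-C}$. The piece therefore contributes $\lesssim\delta^{-C}e^{(\lambda+\lambda')R}$.

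The exponents of $\delta$ in this step depend only on the constants in the admissibility of $\lambda$ and $\lambda'$. This proves (2.5). □

**Longer products**

A space of smooth functions on $\overline X^{l+1}$ is *tempered* if for every $\lambda>0$ there are $C,r$ such that
$$\|1_{\{d(o,y_0)\le R\}}\,\kappa\|_2\le Ce^{\lambda R}\|\kappa\|_{C^r}.$$
For functions supported in a compact set of spanning tuples, (2.2) allows us to omit the indicator, or to insert one in any variable after enlarging $R$.

**Lemma 2.4.** *Let $(y_-,y,y',y_+)$ vary near a point where $y=y'$ has rank one, and where some columns of $y_-,y,y_+$, one from each, form a basis. Then the entries of $y-y'$ and the $2\times2$ minors of $y$ lie in the ideal generated by smooth functions of $(y_-,y,y')$ or of $(y,y',y_+)$ that vanish on $\mathcal N^2$.*

**Proof:** We have
$$y_{ij}-y'_{ij}=\sum_k\big[(y_{ij}y'_{kk}-y_{kj}y'_{ik})+(y_{jk}y'_{ki}-y_{kk}y'_{ji})\big].$$
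So all the functions in question are sums of components of products $u\times v$, where $u,v$ are columns of $y$ or $y'$. Such a product is a smooth combination of the three determinants $\det(u,v,w)$, with $w$ running through the given basis. □

**Proposition 2.5.** *Let $Z\subset\overline X^{l+1}$ be compact.*

a) *If every tuple in $Z$ spans, the smooth functions supported in $Z$ form a tempered space.*

b) *If $y_0+y_l$ has rank at least two on $Z$, the smooth functions supported in $Z$ and vanishing on $\mathcal N^l$ form a tempered space.*

**Proof:** *a) implies b) for the same $l$.* Decompose $\kappa$ smoothly into dyadic pieces $\kappa_\theta$ on which $\det\sum y_i\asymp\theta^2$. By (2.2) only $O(R)$ values of $\theta$ contribute, and a) covers those bounded away from zero.

For small $\theta$, the bottom eigenvector of $y_0+y_l$ is within $O(\theta)$ of that of $\sum y_i$. Divide $\mathbb{RP}^2$ into $O(\theta^{-2})$ cells of diameter $\theta$, and divide $\kappa_\theta$ according to the cell containing the former vector. By (N2) the resulting pieces are orthogonal. Rotate a cell to $e_3$. On the corresponding piece $(y_i)_{33}\le C\theta^2$ for all $i$. By (N2) we may replace the indicator of the cell by smooth cutoffs in the quantities $(y_i)_{33}/\theta^2$.

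Substitute $y_i=m\cdot z_i$ with $m=\operatorname{diag}(1,1,\theta)$. The denominators $\operatorname{tr}(mz_im)$ are bounded below. The new function is supported in a fixed compact set of spanning tuples, and all cutoffs are uniformly smooth. The function $\kappa(m\cdot z)$ is smooth in $(\theta,z)$ and vanishes at $\theta=0$, so its $C^r$-norm is $O(\theta\|\kappa\|_{C^{r+1}})$. By a), each piece has norm at most $C\theta e^{\lambda R}\|\kappa\|_{C^{r+1}}$. Summing the squares over the cells, and then the norms over $\theta$, proves b).

*Proof of a).* For $l=0$ the support is compact in $X$. For $l=1$ use Lemma 2.1, and for $l=2$ use Proposition 2.3. Let $l\ge3$ and argue by induction, locally near a point of $Z$. If a proper consecutive subtuple spans there, apply (N3).

Otherwise $y_0,\dots,y_{l-1}$ and $y_1,\dots,y_l$ have ranges in two different planes. Hence $y_1=\dots=y_{l-1}$ has rank one, and Lemma 2.4 applies to $(y_0,y_1,y_2,y_l)$. Let $\kappa_0$ be $\kappa$ with $y_2$ replaced by $y_1$. Then $T_g(\kappa_0)$ is an operator of length $l-1$, with $a_2a_3$ as one factor, so the induction hypothesis covers it.

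The difference $\kappa-\kappa_0$ is supported on spanning tuples and vanishes where $y_1=y_2$. Localize it again. Near a point with no proper spanning consecutive subtuple, Hadamard's lemma and Lemma 2.4 write it as a sum of smooth multiples of functions of $(y_0,y_1,y_2)$ or $(y_1,y_2,y_l)$ vanishing on $\mathcal N^2$. Apply (N3) and b) to the shorter tuples $(y_0,y_1,y_2)$ and $(y_1,\dots,y_l)$. □

## 3. Invariant cyclic cocycles

**Symbols and residues**

Let $\mathcal S^k$ consist of the smooth functions on $\overline X^{k+1}$ whose derivatives of order less than $10$ vanish on $\mathcal N^k$. Omitting, repeating and rotating variables makes $\mathcal S$ a cocyclic $G$-module. Its Hochschild coboundary $b$ is the Alexander–Spanier differential. Define
$$\Lambda\kappa(a_0,\dots,a_k)=\sum_{h_0=1,\,h_1,\dots,h_k}\Big(\int_G\kappa(g^{-1}h_0o,\dots,g^{-1}h_ko)\,dg\Big)\,a_0(h_k^{-1}h_0)\prod_{i\ge1}a_i(h_{i-1}^{-1}h_i).$$
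The integrand is $O((\|g\|\|g^{-1}\|)^{-10})$, which is integrable on $G$. The map $\Lambda$ is a $G$-invariant cocyclic map to the cochains of $\mathbb C\Gamma$. Its value equals $\int_{\Gamma\backslash G}\operatorname{Tr}(a_0T_g(\kappa))\,dg$. In degree zero it is a multiple of $\tau$.

Mark three of the $k+1$ edges $(i-1,i)$ of the cycle $0,\dots,k$. A *triangle* with this marking is a spanning tuple of rank one matrices that changes only across the marked edges. Such triangles correspond to non-collinear triples in $\mathbb{RP}^2$. They form a connected homogeneous space of $G$, with the invariant measure
$$|\det(v_1,v_2,v_3)|^{-3}\,dv_1\,dv_2\,dv_3,$$
which is symmetric in the three points. The *residue* $\operatorname{res}\kappa$ assigns to each marking the integral of $\kappa$ against this measure. It converges because $\kappa=O(|\det|^5)$.

**Proposition 3.1.** *If $\kappa\in\mathcal S^k$ has residue zero, then $\Lambda\kappa$ is subexponential.*

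**Proof:** *1) Reduction to compact support.* Choose $\chi\in C_c^\infty(X)$ with $\int_G\chi(s^{-1}o)\,ds=1$. Put
$$\kappa_s(y)=\kappa(y)\,\chi\Big(s^{-1}\cdot\tfrac1{k+1}\sum y_i\Big),\qquad\kappa'(z)=\int_G\kappa_s(s\cdot z)\,ds.$$
Let $m=s/\|s\|$. Where $\kappa_s(s\cdot z)\ne0$ we have $s\cdot z_i\le Cmm^T$, and hence $\operatorname{tr}(mz_im^T)\ge c$. Also $\sum z_i\ge c$ there. On this region $\kappa(m\cdot z)$ is smooth in $(m,z)$ and vanishes to order $10$ at singular $m$. So every $C^r$-norm of the integrand is $O((\|s\|\|s^{-1}\|)^{-10})$. Thus $\kappa'$ is smooth and supported in a compact set of spanning tuples. By invariance it has the same $\Lambda$ and the same residue as $\kappa$.

*2) Reduction to functions vanishing on triangles.* On a connected homogeneous space with invariant measure, a compactly supported smooth function of integral zero is a sum $\sum\xi_if_i$, with $\xi_i\in\mathfrak g$ and $f_i\in C_c^\infty$. The spaces of triangles for different markings are disjoint closed submanifolds of the spanning set. Extend the $f_i$ and subtract these sums, which $\Lambda$ annihilates. We may then assume that $\kappa$ vanishes on all triangles.

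*3) Local estimate.* Localize near a spanning tuple. Suppose first that it is not a triangle. We claim that the cycle contains two spanning arcs without a common edge.

If some $y_i$ has rank three, take $\{i\}$ twice. If some $y_i$ has rank two, take the two arcs joining $i$ to an index whose range is not contained in that of $y_i$. If all ranks are one, merging repeated points gives a non-collinear closed polygon in $\mathbb{RP}^2$ with at least four vertices. Call a vertex a corner if it is not collinear with its neighbors. There are at least two corners, and if there are exactly two, they are not adjacent. Three corners cannot be pairwise adjacent. So there are two non-adjacent corners, and they give the required arcs.

Proposition 2.5 a), (N3) and the Cauchy–Schwarz inequality now bound the trace.

Suppose finally that the tuple is a triangle. It consists of three blocks of equal points. Nearby, the ideal of the submanifold of triangles is generated by the $2\times2$ minors of the $y_i$ and by the entries of $y_i-y_{i+1}$ for $i,i+1$ in one block. Apply Lemma 2.4, with $y_-$ the last point of the preceding block and $y_+$ the first point of the following one. For minors take $y'=y$.

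Each resulting term has a factor depending on an arc that joins two neighboring blocks, and this factor vanishes when the arc does not span. Proposition 2.5 b) applies to that arc. The complementary arc meets all three blocks, so Proposition 2.5 a) applies to it. □

**The cohomology of the symbol complex**

Let $\mathcal C^{q,k}=(\Lambda^q\mathfrak p^*\otimes\mathcal S^k)^K$, with the relative Lie algebra differential $d$ in $q$. Its elements may be viewed as $G$-invariant functions on $X^{k+1}$ with values in $q$-forms on $X$. Since $\dim X=5$, we have $\mathcal C^{5,k}=(\mathcal S^k)^K$. Both $\Lambda$ and $\operatorname{res}$ factor through $\overline{\mathcal S}=\mathcal C^{5,\bullet}/d\,\mathcal C^{4,\bullet}$.

**Proposition 3.2.** *Let $\Phi$ be a cyclic cocycle of odd degree in the total complex of $\mathcal C$. Suppose that its component $\Phi_5$ of form degree five has residue zero. Then $\Lambda\Phi_5$ and a multiple $c\tau$ of the trace differ, in the periodic complex of $\mathbb C\Gamma$, by the coboundary of a subexponential cochain.*

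**Proof:** Let $D\kappa$ be the $k$-form on $\overline X$ obtained by restricting $d_1\cdots d_k\kappa$ to the diagonal. Let $I$ integrate $k$-forms over straight simplices. Both are chain maps. They are $G$-equivariant, because $G$ acts projectively. The prism operator
$$Q\kappa(y_0,\dots,y_{k-1})=\sum_j(-1)^j\big(ID\,\kappa(y_0,\dots,y_j,\,\cdot\,)\big)(y_j,\dots,y_{k-1})$$
is $K$-equivariant and satisfies $bQ+Qb=ID-1$.

Both $ID\kappa$ and $Q\kappa$ are integrals of derivatives of $\kappa(Ay)$ with respect to a stochastic matrix $A$. Every such $A$ maps non-spanning tuples to non-spanning tuples. Hence $ID$ and $Q$ preserve $\mathcal S$.

It follows that $ID$ induces an automorphism of the total Hochschild cohomology of $\mathcal C$. Its image consists of alternating, and therefore cyclic, cochains, and it vanishes for $k>5$. By Connes' exact sequence, every cyclic class is the class of a cocycle in this image plus $S$ of a class of lower degree. Iterating and taking components of form degree five, we get
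$$[\Phi_5]=[\kappa_0]+[\kappa_2]+[\kappa_4]\in HP^0(\overline{\mathcal S}).\tag{3.1}$$
Here $\kappa_k=I\alpha_k$, for a $k$-form $\alpha_k$ vanishing to order at least six on $\partial\overline X$.

The kernel of $\Lambda\kappa_k$ is the integral, over straight simplices, of the invariant form $\int_Gg^*\alpha_k\,dg$ on $X$. The $K$-module $\mathfrak p$ is irreducible, orthogonal and of dimension five. So there are no invariant forms of degree two or four. Hence $\Lambda\kappa_2=\Lambda\kappa_4=0$, while $\Lambda\kappa_0=c\tau$.

All terms of (3.1) have residue zero. For $\kappa_0$ there are no markings. The function $\kappa_2$ is alternating and the measure is symmetric. The function $\kappa_4$ vanishes on tuples with a repeated point.

It remains to find a primitive with residue zero. Write $u$ for a marked edge and $1$ for an unmarked one. Omitting the point between two marked edges leaves a non-spanning tuple, which corresponds to the rule $u^2=0$. Thus $\operatorname{res}$ is a surjective cocyclic map from $\overline{\mathcal S}$ onto the weight three part of the cochain module of $\mathbb C[u]/(u^2)$. The periodic cohomology of a part of positive weight vanishes [Go]. So (3.1) already holds in $HP^0(\ker\operatorname{res})$. Apply $\Lambda$ and Proposition 3.1. □

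## 4. A finitely summable extension

**A bundle which is flat along faces**

**Lemma 4.1.** *There exist a finite-dimensional $G$-module $V$ with a $K$-invariant inner product, a $K$-equivariant subbundle $E\subset V$ over $\overline X\setminus\{o\}$ with projection $e$, and a smooth $K$-equivariant map $H:\overline X^2\to\operatorname{End}V$, with the following properties.*

a) *$H(y_0,y_1)H(y_1,y_2)=H(y_0,y_2)$ on $\mathcal N^2$, and $H(y_0,y_1)^*=H(y_1,y_0)$ on $\mathcal N^1$.*

b) *$H(y,y)=\rho(y)e(y)$, where $\rho$ vanishes near $o$ and equals one near $\partial\overline X$.*

c) *$ch_2(E)$ has nonzero integral over spheres around $o$.*

**Proof:** For a unit vector $v$ let $r_v=2vv^T-1$, and put $\varrho(v,v')=(r_vr_{v'})^2$. If $v,v'$ lie in a plane $L$, this is the rotation about $L^\perp$ through four times the angle from $v'$ to $v$. Hence the functions $s:\mathbb P(L)\to\mathbb C^3$ with $s(v)=\varrho(v,v')s(v')$ form a three-dimensional Hermitian space $E'_L$.

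Every $y\ne o$ has a simple top eigenvalue or a simple bottom eigenvalue. In the first case put $E_y=\mathbb C^3$. In the second put $E_y=E'_{L(y)}$, where $L(y)$ is orthogonal to the bottom eigenvector. Glue by evaluation at the top eigenvector $v(y)$. Embed the resulting bundle equivariantly and isometrically in a $G$-module $V$.

If the range of $y$ lies in $L$, there is a canonical unitary $E'_L\to E_y$. For $y,y'$ with ranges in the same $L$, let $H(y,y'):E_{y'}\to E_y$ be the resulting unitary, extended by zero to $V$. This is well defined on $\mathcal N^1$, since $L$ is unique unless $y=y'$ has rank one. Property a) is clear.

Locally $H$ is the restriction of a smooth function:

- Near a pair of rank one matrices it is $\varrho(v(y),v(y'))$.
- Near a pair of ranks one and two it is evaluation at the projection of $v(y)$ to $L(y')$, or the adjoint of this map.
- Near a pair of rank two matrices it is given by a local trivialization of $E'$.

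Patch these extensions and average over $K$. Adding $\rho(y)e(y)-H(y,y)$ gives b).

The rotations about $e_3$ have two fixed points on a sphere around $o$. The tangent weights are $1,2$ at both, with opposite orientations. At the first point $E=\mathbb C^3$ has weights $0,\pm1$. At the second, $E=E'_L$, and a rotation $R_\vartheta$ acts by $R_\vartheta R_{-4\vartheta}$, so the weights are $0,\pm3$. The localization formula gives $\int ch_2(E)=\pm(9-1)/2\ne0$. □

**The extension**

Let $\mathcal H$ be the flat bundle $X\times_\Gamma(\ell^2\Gamma\otimes V)$ over $M$, with connection $d$. Over $x=go$, give $V$ the inner product transported by $g$. For $a\in\mathbb C\Gamma$ let $\pi(a)$ be the section of $\operatorname{End}\mathcal H$ with entries
$$\pi(a)(x)(h,h')=g\,H(g^{-1}ho,\,g^{-1}h'o)\,g^{-1}\,a(h^{-1}h').$$
Fourier expansion of $H$ gives $\|\pi(a)\|_\infty+\|d\pi(a)\|_\infty\le C\|a\|$. Put $\omega(a,a')=\pi(aa')-\pi(a)\pi(a')$. Its symbol $H(y_0,y_2)-H(y_0,y_1)H(y_1,y_2)$ vanishes on $\mathcal N^2$.

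Let $\overline{\mathcal J}$ be the algebra of $C_0$-sections of compact operators on $\mathcal H$. Consider the smooth sections whose entries vanish unless $x$ is within a bounded distance of both $ho$ and $h'o$. Let $\mathcal J$ be their completion in the norm
$$\|t\|_\infty+\|dt\|_\infty+\Big(\int_M\operatorname{Tr}|t|^{10}\Big)^{1/10}.$$
The inclusion $\mathcal J\subset\overline{\mathcal J}$ satisfies the hypothesis of (L3).

**Lemma 4.2.** *The map $\omega$ takes values in $\mathcal J$ and is subexponential.*

**Proof:** The integral $\int_M\operatorname{Tr}|\omega(a,a')|^{10}$ is a value of $\Lambda\kappa$. Here $\kappa$ is the trace of a product of ten symbols, which depend on triples without common edges and vanish on $\mathcal N^2$. So $\kappa\in\mathcal S^{19}$. In a triangle at most one of these triples spans, so $\kappa$ vanishes on triangles. Proposition 3.1 gives the bound.

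Both $\omega(a,a')$ and its derivative are band matrices whose entries tend to zero as $d(x,ho)\to\infty$. Hence smooth truncations converge to $\omega(a,a')$ in $\mathcal J$. □

For a sufficiently large gauge $\varphi$ we obtain a Banach algebra
$$\mathcal T=\{(a,t):a\in\mathcal A_\varphi,\ t-\pi(a)\in\mathcal J\}.$$
Define the $C^*$-algebra $\overline{\mathcal T}$ in the same way from $C^*_r(\Gamma)$ and $\overline{\mathcal J}$. There is a morphism of linearly split extensions
$$\begin{array}{ccccccccc}0&\to&\mathcal J&\to&\mathcal T&\xrightarrow{\ \sigma\ }&\mathcal A_\varphi&\to&0\\&&\downarrow&&\downarrow&&\downarrow\\0&\to&\overline{\mathcal J}&\to&\overline{\mathcal T}&\xrightarrow{\ \bar\sigma\ }&C^*_r(\Gamma)&\to&0.\end{array}\tag{4.1}$$

**Lemma 4.3.** *The lower extension is semisplit, and its class $\xi$ satisfies $j_r(\gamma)\otimes\xi=\xi$.*

**Proof:** For $y\in X\setminus\{o\}$ with least eigenvalue $\mu$, let $y^\flat$ and $y^\sharp$ be the matrices $y-\mu$ and $\log y-\log\mu$, normalized to trace one. They lie on $\partial\overline X$ and have the same kernel. The point $y^\sharp$ is a continuous function of the direction from $o$ to $y$. Put $W(y)=H(y^\sharp,y^\flat)$ and $e^\sharp(y)=e(y^\sharp)$, cut off near $o$. Let these act diagonally on $\mathcal H$.

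Let $y,y'$ tend to infinity at bounded distance from each other, and pass to a convergent subsequence. The limits of $y,y'$ are also those of $y^\flat,y'^\flat$, and they have the same kernel. The points $y^\sharp,y'^\sharp$ have a common limit, whose kernel meets that kernel. So Lemma 4.1 a) applies to these limits. Modulo $\overline{\mathcal J}$ it gives
$$\pi(a)\equiv W^*(a\otimes1)W,\qquad WW^*\equiv e^\sharp,\qquad[e^\sharp,a\otimes1]\equiv0.$$
Hence the extension is semisplit, and $\xi$ is the class of the Kasparov cycle $(C_0(M,\mathcal H),\,a\otimes1,\,2e^\sharp-1)$.

Under the Morita equivalence of $C_0(X)\rtimes\Gamma$ with $C_0(M)$, this cycle is the descent of a cycle in $KK_1^\Gamma(\mathbb C,C_0(X))$. The latter is given by the endomorphism $go\mapsto2e^\sharp(g^{-1}o)-1$ of the bundle $G\times_KV$. The $\gamma$-element acts as the identity on this group, because $C_0(X)$ is proper [Ka]. □

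**The character of the extension**

**Proposition 4.4.** *For sufficiently large $\varphi$, independent of $\Gamma$, one has $\sigma^*\tau=0$ in $HP^0(\mathcal T)$.*

**Proof:** We use Quillen's algebra cochains [Q]. A linear map $\pi$ from an algebra to sections of $\operatorname{End}\mathcal H$ has a curvature $F=d\pi+\omega$. This is an even element of the algebra of form-valued multilinear maps under concatenation. Write $\operatorname{Tr}^\natural$ for the cyclically symmetrized trace, and put $\Phi(\pi)=\operatorname{Tr}^\natural F^{15}$. With the usual signs,
$$(b+d)\Phi(\pi)=0,\qquad\tfrac{d}{ds}\Phi(\pi_s)=15\,(b+d)\operatorname{Tr}^\natural(\dot\pi_sF_s^{14}).\tag{4.2}$$

*1) The character is a multiple of $\tau$.* The first identity also holds for symbols, as one sees by applying it to finitely supported matrices indexed by $X$. Every term of $F^{15}$ contains at least ten factors $\omega$, since $\dim X=5$. So the symbol of $\Phi(\pi)$ is a cyclic cocycle of degree $29$ in the total complex of $\mathcal C$. As in Lemma 4.2, it vanishes on triangles. By Proposition 3.2, for large $\varphi$,
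$$\Big[\int_M\Phi(\pi)\Big]=c\,[\tau]\in HP^0(\mathcal A_\varphi).$$

*2) The multiple is nonzero.* Pair both sides with $[1]$. Regard $e$ as the idempotent $go\mapsto g\,e(g^{-1}o)g^{-1}$ on $X\setminus\{o\}$, regard $\rho$ likewise as a function on $X$, and put $f=\rho e$. Then $c$ is a nonzero multiple of
$$\int_X\operatorname{tr}(df+f-f^2)^{15}.$$
Since $e(de)^je=0$ for odd $j$, the component of degree five of the integrand is a positive multiple of
$$\rho^4(\rho-\rho^2)^{10}\,d\rho\wedge\operatorname{tr}\big(e(de)^4\big).$$
Its integral is nonzero, by Stokes' theorem and Lemma 4.1 c).

*3) The character is exact on $\mathcal T$.* Put $\pi_s(a,t)=(1-s)t+s\,\pi(a)$. Then $\pi_1=\pi\sigma$. The map $\pi_0$ is a homomorphism, so $\Phi(\pi_0)=0$. Both $\dot\pi_s$ and $\omega_s$ are bounded maps into $\mathcal J$.

The five-form component of $\operatorname{Tr}^\natural(\dot\pi_sF_s^{14})$ has ten factors in $\mathcal J$, and its other factors are bounded. By Hölder's inequality, its integral over $M$ is a continuous cyclic cochain on $\mathcal T$. The four-form component and its exterior derivative are integrable for the same reason. Since $M$ is complete, that derivative has integral zero. Integrating (4.2) shows that $\sigma^*\int_M\Phi(\pi)$ is a coboundary. □

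## 5. On the problem of Connes

**Proof of Theorem 0.1:** Take $\varphi$ as in Proposition 4.4. By (L1), the class $[\tau]\in HC^0_{loc}(\mathcal A_\varphi)$ is the boundary of a class in $HC^1_{loc}(\mathcal J)$. By (L3), that class extends to $\overline{\mathcal J}$. Its boundary for the lower row of (4.1) is a class $\eta\in HC^0_{loc}(C^*_r\Gamma)$ which restricts to $[\tau]$ and satisfies $\bar\sigma^*\eta=0$.

By Lemma 4.3, $(1-j_r\gamma)\otimes\xi=0$. The exact sequence in $KK$-theory then shows that $1-j_r\gamma$ factors through $\bar\sigma$. Since $ch_{biv}$ is multiplicative, $\eta$ is $\gamma$-invariant. Proposition 1.3 gives (0.1) for $\varphi_0=2\varphi$. It follows for larger gauges by restriction. □

**Proof of Corollary 0.2:** This follows from Theorem 0.1 and Connes' index formula. There is also a direct argument, which avoids local cyclic cohomology.

Let $z\in K_0(C^*_r\Gamma)=K_0(\mathcal A_\varphi)$. By Lemma 4.3, the boundary of $z-z\otimes j_r\gamma$ in $K_1(\overline{\mathcal J})=K_1(\mathcal J)$ vanishes. So this class lifts to $K_0(\mathcal T)$, and Proposition 4.4 gives $\tau(z)=\tau(z\otimes j_r\gamma)$. The class $z\otimes j_r\gamma$ lies in the image of the assembly map, so its trace is an integer by [At].

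Every idempotent is similar to a projection. Since $\tau$ is faithful, a projection of trace $0$ or $1$ is trivial. □

**Proof of Theorem 0.3:** In the first case $[\tau]=ch_{biv}[\mathcal E_\Gamma]$ on $C^*_r(\Gamma)$, by [P1, Theorem 5.5]. In the second case $\gamma=1$, by [HK]. In both cases $[\tau]$ is $\gamma$-invariant, so Proposition 1.3 applies with $\eta=[\tau]$ and the gauge $\log(1+R)$. □
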